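\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Lbr}{\mathcal{L}_{br}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title[L-Spaces, Branched Covers and Alternating Knots]{L-Spaces, Branched Covers\\and Alternating Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if one cyclic branched cover of degree at least six of an alternating knot is an L-space, then every root of the Alexander polynomial of the knot is real and positive. In particular, an alternating knot with non-zero signature has no L-space cyclic branched cover of degree greater than five. The same bound holds for all non-trivial positive knots, and it is sharp. For knots which are closures of homogeneous braids we decide exactly which covers of degree at least six are L-spaces. The proofs embed the covers as separating hypersurfaces in closed symplectic 4-manifolds.
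\end{abstract}

\maketitle

\section{Introduction}

A rational homology 3-sphere $Y$ is an \textit{L-space} if $\widehat{HF}(Y)$ has the least possible rank, namely $|H_1(Y)|$. Examples include the spherical manifolds and the branched double covers of non-split alternating links \cite{OS05}. The L-space conjecture predicts that an irreducible rational homology sphere fails to be an L-space exactly when its fundamental group is left-orderable, and exactly when it carries a co-oriented taut foliation \cite{BGW13, Ju15}.

Write $\Sigma_n(L)$ for the $n$-fold cyclic branched cover of an oriented link $L\subset S^3$, and put
\[\Lbr(L)=\{n\geq 2:\Sigma_n(L)\text{ is an L-space}\}.\]
This set is $\{2,3,4,5\}$ for the trefoil, and it contains every $n\geq 2$ for the figure-eight knot \cite{Pe09}. In her work on double twist knots, Turner pointed out that no knot was known for which $\Lbr$ is finite and reaches beyond $5$. She asked whether the corresponding threshold for left-orderability can be arbitrarily large \cite{Tu20}. The main general bound on the L-space side is due to Boileau, Boyer and Gordon.

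\begin{theorem}[Theorem 1.1 and Corollary 1.2 in \cite{BBG19}]\label{BBG}
Let $K$ be a non-trivial strongly quasipositive knot and let $n\in\Lbr(K)$. Then every root of $\Delta_K(t)$ has the form $e^{i\theta}$ with $|\theta|<2\pi/n$. If $\Delta_K(t)$ is monic, then $n\leq 5$.
\end{theorem}

Without the monic hypothesis the resulting bound on $n$ depends on $K$, and it is arbitrarily large already for positive knots of genus one. Moreover, most alternating knots are not strongly quasipositive, even up to mirroring. In this paper we obtain the bound $5$ with neither hypothesis.

Call a connected oriented link diagram \textit{homogeneous} if, in each complementary region of its Seifert circles, all crossings have the same sign. Connected alternating diagrams, positive diagrams and closures of homogeneous braids are examples. Each circuit of the Seifert graph then has a sign, and determines a curve on the canonical Seifert surface. Call the diagram \textit{flat} if any two circuits of the same sign have algebraic intersection number zero. For an alternating diagram this says that each of its special alternating Murasugi summands has genus zero.

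\begin{theorem}\label{main}
If $L$ has a homogeneous diagram which is not flat, then $\Sigma_n(L)$ is not an L-space for any $n\geq 6$.
\end{theorem}

\begin{corollary}\label{roots}
Let $K$ be a knot with a homogeneous diagram. If $\Sigma_n(K)$ is an L-space for some $n\geq 6$, then all roots of $\Delta_K(t)$ are real and positive, and the Tristram--Levine signature function of $K$ vanishes. In particular $\Lbr(K)\subset\{2,3,4,5\}$ in the following cases:
\begin{enumerate}
\item $K$ is alternating and $\sigma(K)\neq 0$;
\item $K$ is alternating and $\Delta_K(t)$ has a non-real root;
\item $K$ is a non-trivial positive knot.
\end{enumerate}
\end{corollary}

Issa and Turner observed that the known knots whose cyclic branched covers are all L-spaces have positive real Alexander roots and zero signature function, and they asked whether this holds more generally \cite{IT20}. Corollary \ref{roots} gives a positive answer for knots with homogeneous diagrams, and it needs only one cover. Case (2) includes knots such as $6_3$, whose Alexander polynomial has no root on the unit circle.

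The degree can be lowered when the diagram has more parallel crossings.

\begin{theorem}\label{parallel}
Suppose that two Seifert circles of a homogeneous diagram of $L$ are joined by $q$ crossings. Then $\Sigma_n(L)$ is not an L-space in the following cases:
\begin{enumerate}
\item $n\geq 6$ when $q=3$;
\item $n\geq 4$ when $q=4$ or $5$;
\item $n\geq 3$ when $q\geq 6$.
\end{enumerate}
If the diagram is alternating and $q\geq 6$, then $\Lbr(L)=\{2\}$.
\end{theorem}

These bounds are best possible, because the remaining covers of the torus link $T(2,q)$ are spherical.

\subsection{Symplectic 4-manifolds}
Ozsv\'ath and Szab\'o proved that a manifold $Y_0$ with a co-oriented taut foliation is not an L-space \cite{OS04}. They use the two contact structures of Eliashberg and Thurston \cite{ET98} to cap off both ends of $Y_0\times[-1,1]$ symplectically. We attach Weinstein handles to both ends before capping off. The closed manifold then contains the result of performing both sets of surgeries on $Y_0$.

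For us $Y_0$ is one of the torus bundles $\Sigma_6(T(2,3))$, $\Sigma_4(T(2,4))$ and $\Sigma_3(T(2,6))$. The positive crossings of $L$ give handles on one end, and the negative crossings give handles on the other. The main point is that the second set can be made Legendrian for a circle-invariant contact structure on $-Y_0$, of the kind studied by Lutz and Giroux \cite{Lu77,Gi01}.

\subsection{The set of L-space indices}
Boileau, Boyer and Gordon suggest that $\Lbr(K)$ is always an initial segment of $\{n:n\geq 2\}$. We can describe its part above $5$ completely for closures of homogeneous braids, that is, braids in which each generator occurs with only one sign. Let $E_g$ be the two-bridge knot of genus $g$ which bounds a linear plumbing of $2g$ Hopf bands of alternating signs. Thus $E_1$ is the figure-eight knot.

\begin{corollary}\label{braids}
For a non-trivial knot $K$ which is the closure of a homogeneous braid, the following are equivalent:
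\begin{enumerate}
\item $\Sigma_n(K)$ is an L-space for some $n\geq 6$;
\item $\Sigma_n(K)$ is an L-space for every $n\geq 2$;
\item $K$ is a connected sum of knots $E_g$.
\end{enumerate}
\end{corollary}

\begin{remark}
Our results concern the Floer-theoretic side of the L-space conjecture. We construct neither left-orders nor taut foliations, so Turner's question on left-orderability is not answered here. We also do not decide the converse of Theorem \ref{main}, or the shape of $\Lbr(K)\cap\{3,4,5\}$ in general.
\end{remark}

\subsection{Outline}
Section \ref{criterion} contains the symplectic criterion. In Section \ref{surgery} we describe $\Sigma_n(L)$ by surgery on a trivial open book. Section \ref{bundles} treats the three torus bundles and their contact structures. In Section \ref{surfaces} we combine these to prove a theorem about Seifert surfaces, from which the results above are deduced in Section \ref{diagrams}.

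\subsection{Conventions}
Floer homology is taken with $\mathbb{Z}/2$ coefficients. Contact structures are positive and co-orientable, and $-Y$ is $Y$ with its orientation reversed. The core of the positive Hopf band has surface framing $-1$. Our notion of a homogeneous diagram is slightly narrower than that of Cromwell \cite{Cr89}, who allows different blocks of the Seifert graph in one region to have different signs.

A Seifert surface is \textit{quasinegative} if its mirror image is quasipositive. We use three facts about quasipositive surfaces.
\begin{itemize}
\item[(Q1)] A quasipositive surface is isotopic to the ribbon of a Legendrian graph in the standard contact $S^3$ \cite{BI09}.
\item[(Q2)] A Murasugi sum of quasipositive surfaces is quasipositive \cite{Ru98}.
\item[(Q3)] A canonical Seifert surface is quasipositive if every circuit of its Seifert graph has more positive edges than negative edges \cite[Theorem B]{FLL23}.
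\end{itemize}
For open books, ribbons and the Legendrian realization principle for graphs, see \cite{Et06,Ho00}.

\section{Surgery on Both Ends of a Product}\label{criterion}

A \textit{surgery datum} $(\cH,\Lambda)$ on a closed 3-manifold $Y$ consists of a set $\cH$ of 4-dimensional 1-handles attached along $Y$, and a framed link $\Lambda$ in the resulting 3-manifold. It determines a cobordism built on $Y$. Its \textit{support} is the part of $Y$ covered by the handles: the feet of the 1-handles, together with a neighborhood of $\Lambda\cap Y$.

\begin{definition}
A surgery datum is \textit{Weinstein} for a contact structure $\xi$ on $Y$ if, after an isotopy and after extending $\xi$ over the 1-handles in the standard way, $\Lambda$ is the union of
\begin{enumerate}
\item a Legendrian link whose framing is one less than the contact framing, and
\item a split unlink, possibly empty, with all framings $-1$.
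\end{enumerate}
\end{definition}

A surgery datum on $Y$ is also one on $-Y$, with all surgery coefficients negated.

\begin{proposition}\label{both}
Let $Y_0$ be a closed connected oriented 3-manifold, and let $\xi_+$ and $\xi_-$ be contact structures on $Y_0$ and $-Y_0$. Suppose that some closed 2-form $\omega$ is nowhere zero on $\xi_+$ and nowhere zero on $\xi_-$. Let $(\cH_\pm,\Lambda_\pm)$ be surgery data with disjoint supports which are Weinstein for $(\pm Y_0,\xi_\pm)$, and let $Y$ be the result of performing both surgeries.

Then $Y$ separates a closed symplectic 4-manifold into two pieces with $b_2^+>0$. In particular, $Y$ is not an L-space.
\end{proposition}

\begin{proof}
Choose a 1-form $\theta$ with $\theta\wedge\omega>0$. For small $\epsilon>0$ the form $\omega+\epsilon\, d(t\theta)$ makes $Y_0\times[-1,1]$ a weak filling of $(Y_0,\xi_+)\sqcup(-Y_0,\xi_-)$, with suitable co-orientations. A weak filling extends over 1-handles and over the 2-handles of a Legendrian surgery \cite{EH02}, \cite[Chapter 6]{Ge08}. A 2-handle along a split $(-1)$-framed unknot is a blow-up. So if we attach the handles of $(\cH_\pm,\Lambda_\pm)$ along $Y_0\times\{\pm1\}$, we obtain a weak filling $Z$ with two boundary components. The isotopies which make the two links Legendrian do not change the diffeomorphism type of $Z$, and they need not be related to each other.

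Cap off both boundary components symplectically \cite{El04,Et04}. The caps can be chosen to have $b_2^+$ as large as we like, as in \cite{OS04}. Call the resulting closed symplectic manifold $X$.

Let $A_\pm\subset Y_0$ be the two supports. Choose $h:Y_0\to[-1,1]$ equal to $\pm1$ near $A_\pm$. In the graph of $h$, replace $A_\pm\times\{\pm1\}$ by the part of $\partial Z$ which lies on the corresponding handles. This hypersurface is a copy of $Y$, and it separates the two caps.

If $Y$ were an L-space, it would be an admissible cut of $X$ with $HF_{\mathrm{red}}(Y)=0$, and the Ozsv\'ath--Szab\'o invariant of $X$ would vanish. This invariant is non-zero for a closed symplectic manifold; see the proof of \cite[Theorem 1.4]{OS04}.
\end{proof}

\section{A Surgery Description of the Branched Covers}\label{surgery}

For a compact connected oriented surface $F$ with boundary, let $M(F)=\partial(F\times D^2)$. It has an open book with pages $F\times\{t\}$, $t\in\mathbb{R}/\mathbb{Z}$, and trivial monodromy, and we give it the supported contact structure. Attaching a band to $F$ attaches a Weinstein 1-handle to $F\times D^2$, with its feet at two points of the binding.

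The following construction is in the spirit of \cite{AK80}. Let $F\subset S^3$ be a Seifert surface, written as a disc $D$ with bands. Identify $S^3$ with $M(D)$ so that $D$ is the page $0$ and every band leaves $\partial D$ along the page $1/2$. Any other page would serve equally well, up to isotopy. Each band $b$ now appears twice in $M(F)$: once as it lies in $S^3$, and once as the band $b\times\{1/2\}$ which runs over its 1-handle. These two copies form an annulus. Let $c_b$ be the core of this annulus, framed by the annulus, and put
\[\cC(F)=\bigcup_b c_b\subset F\times(0,1).\]
The curve $c_b$ runs once over the handle of $b$ and over no other handle. If $F'$ is the union of $D$ and some of the bands, then $\cC(F')$ is a sublink of $\cC(F)$.

If $U$ is an unlink in $S^3\setminus F$, we regard it as a link in $D\times(0,1)$ with all framings $+1$. Let $F^U\subset S^3$ be the image of $F$ after this surgery on $U$.

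\begin{lemma}\label{layers}
Surgery on $\cC(F)$ turns $F\times(0,1)$ into the complement of $F$ in $S^3$. Hence $\Sigma_n(\partial F^U)$ is obtained by dividing $M(F)$ along $n$ pages into layers $F\times(0,1)$, and doing surgery on a copy of $\cC(F)\cup U$ in each layer.
\end{lemma}

\begin{proof}
The 2-handle along $c_b$ cancels the 1-handle of $b$. To carry out the cancellation we slide the band of the page over this 2-handle. By our choice of framing, this puts it in the position of $b$ in $S^3$. So the page $0$ becomes $F\subset S^3$. The second statement is the usual construction of a cyclic branched cover by cutting along a Seifert surface.
\end{proof}

If $F$ is the ribbon of a Legendrian graph in some contact manifold, then a standard neighborhood of the graph is a product $F\times(0,1)$. We call it the \textit{contact handlebody} on $F$. It can be shrunk into any neighborhood of the graph by a contact isotopy. Each layer of $M(F)$ contains such a handlebody.

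\begin{lemma}\label{legendrian}
Let $F$ be quasipositive.
\begin{enumerate}
\item In the contact handlebody on $F$, the link $\cC(F)$ is isotopic to a Legendrian link whose framing is one less than the contact framing.
\item Suppose that the union $F_0$ of $D$ and some of the bands is a fiber surface. Then Legendrian surgery on the sublink $\cC(F_0)$, in each of $m$ layers of $M(F_0)$, gives the contact structure on $\Sigma_m(\partial F_0)$ supported by the lifted open book.
\end{enumerate}
\end{lemma}

\begin{proof}
By (Q1) and Legendrian realization, $F$ is the ribbon of a Legendrian graph with one vertex and with one edge for each band. Work in $\mathbb{R}^3$ with the contact form $dz+r^2d\varphi$. Put the vertex at the origin, with the edges radial near it. Apply a contact dilation $(r,z)\mapsto(sr,s^2z)$ with $s$ large, and take $D$ to be the unit disc of the plane $z=0$. This disc is a page of the disc open book of the standard $S^3$, and the rest of the plane is the opposite page. The edges now leave $\partial D$ along Legendrian radii of the page $1/2$, and otherwise miss $D$. Completing them by the Legendrian cores of the bands $b\times\{1/2\}$ makes $\cC(F)$ Legendrian in the complement of the page $0$. Hence it is Legendrian in a contact handlebody.

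Away from $\partial D$ and the handle, the surgery framing of $c_b$ is the framing of the ribbon, which is the contact framing. Near $\partial D$ and on the handle, both framings are given by a fixed model. Their difference is therefore a universal constant. To find it, let the edge be the union of a diameter of $D$ and a diameter of the opposite page. Then $F$ is the positive Hopf band, and $c_b$ is the Legendrian core of a page, so its contact framing is the page framing. The monodromy of $F$ is a right-handed Dehn twist, so the surgery framing is one less. This proves (1).

For (2), surgery in a single layer gives a Stein fillable structure on $S^3$. So the surgered layer is tight. As a sutured manifold it is the exterior of $F_0$, which is a product, and a product sutured manifold has only one tight contact structure \cite{To00}. Thus each surgered layer is again a contact handlebody, and their union is supported by the open book.
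\end{proof}

\section{Three Circle Bundles}\label{bundles}

Fix $(q,m)\in\{(3,6),(4,4),(6,3)\}$. Let $F_0$ be the fiber surface of the positive torus link $T(2,q)$. It consists of two discs joined by $q$ half-twisted bands. We call the $q$ arcs across these bands the \textit{co-cores}. They cut $F_0$ into two discs, which we call the \textit{polygons}.

\subsection{The open book and the fibration}
The manifold $Y_0=\Sigma_m(T(2,q))$ is the link of the singularity $x^2+y^q+z^m=0$. The lifted open book has binding $K_0=\{z=0\}$ and pages $\{\arg z=\text{const}\}$. The circle acts on $Y_0$ with weights $(3,2,1)$, $(2,1,1)$ or $(3,1,2)$ respectively. This action is free and its quotient is an elliptic curve. So we have a circle bundle
\[\pi:Y_0\to B\]
over a torus. The binding is a union of fibers, and all other fibers are positively transverse to the pages.

Identify the interior of $F_0$ with $\{x^2+y^q=1\}$. The co-cores are the arcs on which $y^q\in[1,\infty)$. Flowing along the fibers through one layer gives the periodic monodromy $h(x,y)=(-x,e^{2\pi i/q}y)$, which permutes the co-cores. It follows that the co-cores in all $m$ lifts of $F_0$ project to one embedded graph $\mathcal{E}\subset B$, with vertex set $\pi(K_0)$. Each face of $\mathcal{E}$ is finitely covered by the interior of a polygon. So the faces are discs, and these coverings are homeomorphisms.

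When $q=3$, the interior of each page projects homeomorphically onto $B\setminus\pi(K_0)$, and $\mathcal{E}$ is the one-vertex triangulation of the torus. When $q$ is even, $\mathcal{E}$ has two vertices and every edge joins one to the other. Since the faces are discs, $\mathcal{E}$ contains an essential simple closed curve $\ell$, and in all cases $\ell$ passes through every vertex. Fix a thin annular neighborhood $A$ of $\ell$.

Over a small disc in $A$ about each vertex, choose positively oriented coordinates $(r,\varphi,w)$. Here $(r,\varphi)$ are polar coordinates, $w$ is the fiber coordinate, and $\arg z=\varphi+cw$, where $c>0$ is the weight of $z$. Let $\alpha$ be a connection form which equals $c^{-1}d(\arg z)$ away from these discs and has the form $dw+\kappa(r)\,d\varphi$ over them. We call $\ker\alpha$ the \textit{horizontal} plane field. If an arc in $B$ is radial inside the small discs and meets the vertices only at its endpoints, then its horizontal lifts lie in pages.

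\subsection{Invariant contact structures}
An invariant 1-form on $Y_0$ can be written $\eta=f\alpha+\beta$, where $f$ is a function and $\beta$ is a 1-form on $B$. Then
\begin{equation}\label{contact}
\eta\wedge d\eta=\alpha\wedge\left(f^2d\alpha+f\,d\beta+\beta\wedge df\right).
\end{equation}
For fixed $f$ this is affine in $\beta$. By rescaling and Gray's theorem, two invariant contact structures which induce the same orientation and have isotopic regions $\{f>0\}$ are isotopic; compare \cite{Lu77,Gi01}.

\begin{lemma}\label{pair}
There are contact structures $\xi_\pm$ on $\pm Y_0$, and a closed 2-form which is nowhere zero on either of them, such that:
\begin{enumerate}
\item $\xi_+$ is supported by the lifted open book;
\item $\xi_-$ is invariant, and its region $\{f>0\}$ is isotopic to the interior of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose oriented coordinates $(u,v)\in(\mathbb{R}/\mathbb{Z})^2$ on $B$ with $\ell=\{u=0\}$. Since $\int_B d\alpha>0$, there is a connection form $\alpha'$ with $d\alpha'>0$. Put
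\[\eta_+=du+\epsilon\alpha',\qquad \eta_-=du+\epsilon\left(\cos(2\pi u)\,\alpha'-C\sin(2\pi u)\,dv\right).\]
Apply (\ref{contact}) with $\alpha'$ in place of $\alpha$. The expressions in parentheses are $\epsilon^2d\alpha'$ and $\epsilon^2(\cos^2(2\pi u)\,d\alpha'-2\pi C\,du\wedge dv)$. So for large $C$ and all $\epsilon>0$, the form $\eta_\pm$ is a positive contact form on $\pm Y_0$. The Reeb field of $\eta_+$ is tangent to the fibers, which gives (1), and (2) is clear.

The form $\omega=dv\wedge\alpha'$ is closed and is nowhere zero on $\ker du$. Both plane fields converge to $\ker du$ as $\epsilon\to0$, so any small $\epsilon$ will do.
\end{proof}

\begin{lemma}\label{realize}
Let $\mathcal{G}\subset B$ be a graph transverse to $\partial A$, with no vertex on $\partial A$. Suppose that every component of $B\setminus\mathcal{G}$ meets $\partial A$. Then $\xi_-$ is isotopic to an invariant contact structure with the following properties.
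\begin{enumerate}
\item It is horizontal over the vertices of $\mathcal{G}$, and the horizontal lifts of the edges are Legendrian.
\item Along such a lift it makes one half-turn relative to the horizontal, left-handed in $-Y_0$, for each point where the edge crosses $\partial A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The hypothesis says that $\mathcal{G}$ is non-isolating for the dividing set $\partial A$. The proof of the Legendrian realization principle \cite{Ho00} gives a singular foliation of $B$, divided by $\partial A$, in which $\mathcal{G}$ is a union of leaves and singular points, with radial singularities at the vertices. In other words, it gives $f$ and $\beta$ such that $\{f\geq0\}=A$ and $f\,d\beta+\beta\wedge df<0$, where $\beta$ vanishes on the tangents to the edges and at the vertices. Multiply $\beta$ by a large constant. By (\ref{contact}), $f\alpha+\beta$ is then a contact form on $-Y_0$. Its kernel is isotopic to $\xi_-$ and satisfies (1).

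The contact plane contains the fiber direction exactly over $\partial A$. At each such point of a lifted edge, the contact condition makes it pass through this position in the left-handed sense. This gives (2).
\end{proof}

\subsection{Crossing circles}
A \textit{crossing circle} of $F_0$ is the boundary of a small disc in $S^3$ which meets $F_0$ transversely in a co-core. Let $q=3$. Joining the midpoints of the co-cores in each polygon gives three closed curves $\mu_1,\mu_2,\mu_3\subset F_0$. Each runs over two of the bands, and any two of them cross once. Their images in $B$ are parallel to the three edges of $\mathcal{E}$. We number them so that $\mu_1$ is parallel to $\ell$. Then the image of $\mu_1$ misses $A$, and the other two images cross $\partial A$ twice each.

\begin{lemma}\label{circles}
In the exterior $F_0\times[0,1]$ of the trefoil fiber, the link formed by the three crossing circles is isotopic to a link which projects onto $\mu_1\cup\mu_2\cup\mu_3$. The disc framing of each component is its page framing plus one.
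\end{lemma}

\begin{proof}
Use the product structure given by the fibers. The monodromy $h$ has fractional Dehn twist coefficient $1/6$, and it cyclically permutes the six endpoints of the co-cores. So the crossing circle at a co-core $a$ consists of $a\times\{0\}$, $h^{-1}(a)\times\{1\}$, and two meridional arcs. Each meridional arc projects onto the segment of $\partial F_0$ between an endpoint of $a$ and the adjacent endpoint of $h^{-1}(a)$. These two segments lie in different polygons, and the three circles together use each of the six segments once.

In each polygon the projection of a circle thus consists of half a co-core, a boundary segment, and half of another co-core. Straighten this arc, keeping the two midpoints fixed. The six regions swept out have disjoint interiors, and the two strands over any co-core are at different heights. So this is an isotopy of the link.

Finally, $\mu_i$ is the core of a positive Hopf band, so its page framing is $-1$ relative to its disc framing.
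\end{proof}

\section{Seifert Surfaces with a Torus Link Core}\label{surfaces}

We keep the notation of Section \ref{bundles}.

\begin{theorem}\label{surfacetheorem}
Let $F\subset S^3$ be a Seifert surface obtained from $F_0$ by attaching two sets of bands $\cB_+$ and $\cB_-$, and write $F_\pm=F_0\cup\cB_\pm$. Let $U\subset S^3\setminus F$ be an unlink, which is empty unless $q=3$. Assume the following.
\begin{enumerate}
\item The surface $F_+$ is quasipositive.
\item After an isotopy of $F_-\cup U$, the surface $F_-$ is a Murasugi sum of $F_0$ with quasinegative surfaces $N_1,\ldots,N_s$. The summing discs $D_1,\ldots,D_s\subset F_0$ are disjoint and miss the co-cores, and $N_i$ lies in a thin ball on one side of $D_i$. The link $U$ consists of parallel copies of crossing circles of $F_0$.
\end{enumerate}
Then for every $n\geq m$ the manifold $\Sigma_n(\partial F^U)$ separates a closed symplectic 4-manifold into two pieces with $b_2^+>0$, and so is not an L-space.
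\end{theorem}

Nothing is assumed about how the bands of $\cB_+$ link those of $\cB_-$, or how they link $U$.

\begin{proof}
Let $D$ be the disc obtained by cutting $F_0$ along $q-1$ of the co-cores. Describe $\Sigma_n(\partial F^U)$ as in Lemma \ref{layers}. Surgery on $\cC(F_0)$ in the first $m$ layers of $M(F_0)$ gives $Y_0$. We divide the remaining handles into two surgery data on $Y_0$.
\begin{itemize}
\item $\cH_+$ consists of the 1-handles of $\cB_+$. The link $\Lambda_+$ consists of the curves $c_b$, $b\in\cB_+$, in all layers, and of $\cC(F_0)$ in the last $n-m$ layers.
\item $\cH_-$ consists of the 1-handles of $\cB_-$. The link $\Lambda_-$ consists of the curves $c_b$, $b\in\cB_-$, and of $U$, in all layers.
\end{itemize}
The supports are disjoint, and performing both surgeries gives $\Sigma_n(\partial F^U)$. By Lemma \ref{legendrian} applied to $F_+$, the first datum is Weinstein for $(Y_0,\xi_+)$. By Proposition \ref{both} and Lemma \ref{pair}, it remains to show that the second is Weinstein for $(-Y_0,\xi_-)$. From now on we forget the first datum.

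\smallskip
\textit{Step 1: the position of $\Lambda_-$.}
The thin ball containing $N_i$ can be taken to be $D_i\times[0,\epsilon]$ or $D_i\times[1-\epsilon,1]$. So in each layer the curves coming from $\cB_-$ form links $\cC(N_i)$ lying in $N_i\times(0,\epsilon)$ or in $N_i\times(1-\epsilon,1)$, while $\cC(F_0)\cup U$ lies in $F_0\times(\epsilon,1-\epsilon)$.

The last $n-m$ layers are products in $Y_0$, and we compress them into a thin wedge of pages. The copies of $U$ in these layers lie in the balls $D\times(\epsilon,1-\epsilon)$. They form a split unlink, with framings $-1$ in $-Y_0$. The rest of $\Lambda_-$ has two parts:
\begin{itemize}
\item[(a)] finitely many links $\cC(N_i)$, each in a thin neighborhood of a copy of $N_i$ in a page of its own, close to one of the $m$ lifts of $F_0$;
\item[(b)] a copy of $U$ in each of the $m$ lifts of the exterior of $F_0$, between the pages used in (a).
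\end{itemize}

\smallskip
\textit{Step 2: a graph in the base.}
We choose a \textit{hub} in the closure of each face of $\mathcal{E}$, disjoint from $A$. If $q\neq3$, the hub is a point of the face. If $q=3$, it is the arc in which the image of $\mu_1$ crosses the face.

Consider one of the copies of $N_i$ in (a). Its disc $D_i$ lies in a polygon, which projects to a face. Each foot $p\in K_0$ of a band of $N_i$ determines a ray in the page, and this ray projects to a radial segment at the vertex $\pi(p)$. The feet are not endpoints of co-cores, and the page is close to a lift of $F_0$. So this segment points into a corner of the face. Extend it inside the face to an arc which crosses $\partial A$ exactly once and ends on the hub. We call this arc a \textit{leg}. If $q=3$, the curves $\mu_j$ cut each face into a central triangle and three corner triangles. In this case we keep the leg in its corner triangle and let it end at an endpoint of the hub.

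Do this for all feet and all pages in (a), choosing distinct legs to have disjoint interiors. Let $\mathcal{G}$ be the union of the legs and, if $q=3$, of the images of $\mu_1,\mu_2,\mu_3$. Every component of $B\setminus\mathcal{G}$ meets $\partial A$. For $q\neq3$ this holds because every edge of $\mathcal{G}$ crosses $\partial A$. For $q=3$, every component contains points outside $A$, and its closure contains either the vertex of $\mathcal{E}$ or the midpoint of $\ell$. So we may take $\xi_-$ to be as in Lemma \ref{realize}.

\smallskip
\textit{Step 3: the links in (a).}
In the page containing a given copy of $N_i$, the hub and the relevant legs lift to a Legendrian tree whose leaves include the feet of $N_i$. We compare the contact planes with the page along this tree. Along the hub there is no net twisting, because the hub misses $\partial A$.

Near the binding, write a plane containing $\partial_r$ as $\ker(\cos\vartheta\,dw+\sin\vartheta\,r\,d\varphi)$. A positive contact structure on $Y_0$, such as $\ker(dw+r^2d\varphi)$, turns in the direction of increasing $\vartheta$ as $r$ grows. Now travel along a lifted leg away from the binding, and measure angles from the horizontal.
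\begin{itemize}
\item The tangent plane of the page is $\ker(c\,dw+d\varphi)$ near the binding, and is horizontal outside the small disc. Its angle changes from $\pi/2$ to $0$.
\item The leg crosses $\partial A$ once. So by Lemma \ref{realize} the angle of $\xi_-$ changes from $0$ to $-\pi$.
\end{itemize}
Relative to the page, $\xi_-$ therefore turns through $-\pi/2$. This is a left-handed quarter-turn in $-Y_0$. It is exactly the turning of the standard contact structure of $M(D)$, relative to a page, along a radius from the binding to the center.

At each foot, the binding is transverse to $\xi_-$ and the legs are radial Legendrian arcs, as they are in $M(D)$. Attach the handles $\cH_-$ there by the standard model. Add to each tree the Legendrian cores of the bands of $N_i$ in its page. We obtain disjoint Legendrian graphs. Along each of them the contact planes twist relative to the page just as they do along the Legendrian spine of a page of a trivial open book. Hence the ribbon of each graph is isotopic to its neighborhood in the page, which is isotopic in the page to the given copy of $N_i$.

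Thus each link in (a) can be isotoped into a contact handlebody on $N_i$, within its own wedge of pages. With the orientation of $-Y_0$, this link is $\cC(\overline{N_i})$, where $\overline{N_i}$ is the mirror image of $N_i$. Since $\overline{N_i}$ is quasipositive, Lemma \ref{legendrian} makes the link Legendrian with the required framing.

\smallskip
\textit{Step 4: the links in (b).}
Here $q=3$. In a middle page of each of the $m$ exteriors, the curves $\mu_1,\mu_2,\mu_3$ are Legendrian. By Lemma \ref{realize}, their contact framings relative to the page are $0$, $-1$ and $-1$ in $-Y_0$. Each double point can be resolved in either way by a small Legendrian isotopy of one curve. By Lemma \ref{circles} we obtain a Legendrian representative of the link of three crossing circles.

In $-Y_0$ the disc framing of a crossing circle is its page framing minus one. So after stabilizing $\mu_1$ once, all three contact framings agree with the disc framings. Legendrian push-offs of these curves then realize any number of parallel crossing circles. Their surgery coefficients in $-Y_0$ are $-1$ relative to the disc framing, as required.

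Hence $(\cH_-,\Lambda_-)$ is Weinstein for $(-Y_0,\xi_-)$.
\end{proof}

\section{Homogeneous Diagrams}\label{diagrams}

Fix a homogeneous diagram of $L$. Let $G$ be its Seifert graph and $S$ its canonical surface, with nested Seifert discs stacked upwards. For a complementary region $\rho$ of the Seifert circles, let $G_\rho\subset G$ consist of the circles bounding $\rho$ and the crossings in $\rho$. It is a connected bipartite graph embedded in the sphere. The corresponding subsurface $S_\rho$ is the canonical surface of a special diagram, and its discs face up or down according to the color of the vertex. The regions and circles form the vertices and edges of a tree, and $S$ is the Murasugi sum of the $S_\rho$ along this tree \cite{Cr89}. Every circuit of $G$ lies in some $G_\rho$.

\subsection{Finding a trefoil}
We want to untwist some bands of $S$ so that a trefoil fiber appears, while the positive summands stay quasipositive. The bands to be untwisted will form a matching $\mathcal{M}$, that is, a set of edges of $G$ no two of which share a vertex. A circuit is \textit{$\mathcal{M}$-alternating} if it has length at least four and every second edge belongs to $\mathcal{M}$. Give the edges of $\mathcal{M}$ weight $-1$ and all other edges weight $1$.

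\begin{lemma}\label{matching}
Suppose that two positive circuits have non-zero intersection number on $S$. Then there are a subgraph $\Theta\subset G$ of positive edges, and a matching $\mathcal{M}\subset\Theta$ with no $\mathcal{M}$-alternating circuit in $G$, of one of the following types.
\begin{itemize}
\item[(A)] $\Theta$ is the union of two circuits of weight $2$. They lie on opposite sides of a Seifert circle $C$, their edges alternate around $C$, and no edge of $\mathcal{M}$ meets $C$.
\item[(B)] $\Theta$ lies in one $G_\rho$ and is the union of three internally disjoint paths of weight $1$ between two vertices $u$ and $v$. No edge of $\mathcal{M}$ meets $u$ or $v$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that the two circuits lie in different regions. Then they meet at a single circle $C$, around which their edges alternate. In each circuit keep the two edges at $C$. Replace the rest by a shortest path with the same endpoints in the corresponding graph $G_\rho\setminus C$. This path has an odd number of vertices, and we match all but one of them using edges of the path. The circuit now has weight $2$. Non-consecutive vertices of a shortest path are not adjacent, so there is no $\mathcal{M}$-alternating circuit. This is type (A).

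Now suppose that the circuits $a$ and $b$ both lie in $G_\rho$. An \textit{ear} of $a$ is a path which has its endpoints on $a$ and is otherwise disjoint from it. An ear lies on one side of $a$ in the sphere. If its endpoints have the same color, it also leaves and returns on the same side of $a$ in $S_\rho$, so it contributes nothing to intersection numbers with $a$. Since $a\cdot b\neq0$, some ear of $a$ has odd length.

Let $\gamma$ be a shortest circuit of $G_\rho$ which has an odd ear. Let $Q=(u,q_1,\ldots,q_{2k},v)$ be a shortest odd ear of $\gamma$, with $u$ black and $v$ white. Non-consecutive vertices of $\gamma$ are not adjacent. Indeed, an edge joining them would cut off a shorter circuit, having the rest of $\gamma$ as an odd ear. Similarly, non-consecutive vertices among $q_1,\ldots,q_{2k}$ are not adjacent. Put $\Theta=\gamma\cup Q$. It consists of three odd paths from $u$ to $v$, and we let $\mathcal{M}$ match the interior vertices of each path in consecutive pairs. Each path then has weight $1$.

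Suppose that there is an $\mathcal{M}$-alternating circuit. Its vertices lie in $\Theta\setminus\{u,v\}$, and by the previous paragraph it must contain edges from the interior of $Q$ to $\gamma$. If $q_i$ is adjacent to a white vertex of $\gamma$, we obtain an odd ear of length $i+1$ starting at $u$, so $i=2k$. In the same way, only $q_1$ can be adjacent to a black vertex of $\gamma$. So the circuit has the form
\[y,\ q_1,\ \ldots,\ q_{2k},\ y',\ \ldots,\ y,\]
with $y$ black and $y'$ white. Its last part runs along one of the two arcs of $\gamma\setminus\{u,v\}$ and begins with an edge of $\mathcal{M}$. When that arc is directed from $u$ to $v$, its matched edges go from white to black. Hence $u,y',y,v$ occur in this order on $\gamma$. But then $u\,q_1\,y$ and $y'\,q_{2k}\,v$ are disjoint paths on the same side of $\gamma$ whose endpoints alternate. This contradicts planarity, so $\Theta$ is of type (B).
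\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Mirroring $L$ only reverses the orientation of $\Sigma_n(L)$. So we may assume that two positive circuits have non-zero intersection number. Take $\Theta$ and $\mathcal{M}$ from Lemma \ref{matching}. Call the one or two regions which contain edges of $\Theta$ the \textit{core regions}, and place the point at infinity in one of them.

Let $e=xy$ be an edge of $\mathcal{M}$, lying in $G_\rho$. The graph $(\Theta\cap G_\rho)\setminus\{x,y\}$ is connected. So it lies in a single face of the subgraph formed by all edges from $x$ to $y$. Let $E(e)$ be the part of $G_\rho$ outside this open face. Thus $E(e)$ consists of the edges from $x$ to $y$ and everything between them. The subgraphs $E(e)$ are pairwise disjoint, and the edges of $E(e)$ at $x$ are consecutive. Let $u_e$ be a small circle surrounding the corresponding bands, next to the disc of $x$.

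Let $F$ be obtained from $S$ by $(-1)$-surgery on all the $u_e$. Then $S=F^U$, where $U$ is the unlink formed by the same circles. The surface $F$ is again a Murasugi sum of surfaces $F_\rho$, and $F_\rho=S_\rho$ unless $\rho$ is a core region.

We claim that $F_\rho$ is quasipositive when $\rho$ is a core region. It is isotopic to the canonical surface of the following plane graph. For each $e=xy$ in $\mathcal{M}\cap G_\rho$, split $x$ into one vertex carrying the edges of $E(e)$ and one carrying the other edges, and join these two vertices by a path of two negative edges. A circuit contained in one $E(e)$ is positive. Any other circuit which passes through $E(e)$ gains a total sign of at least $-1$ in doing so. Replace each such passage by $e$. This gives a circuit of $G_\rho$ whose weight is at most the total sign of the original circuit, and which contains no other edge parallel to an edge of $\mathcal{M}$. Since $\mathcal{M}$ is a matching and this circuit is not $\mathcal{M}$-alternating, its weight is positive. The claim follows from (Q3).

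Extend a spanning tree of $\Theta$ to a spanning tree $T$ of $G$. Let $F_0\subset F$ consist of all Seifert discs and the bands of $\Theta\cup T$. Let $\cB_+$ and $\cB_-$ be the remaining positive and negative bands. Retracting the branches of $T$ onto $\Theta$ shows that $F_0$ is the fiber of the positive trefoil. In type (B) each of the three paths has become a band with one positive half-twist, and we take the co-core of one crossing on each path. In type (A), $F_0$ is a plumbing of two positive Hopf bands. Two co-cores are taken across crossings of the two circuits, and the third is a diagonal of the plumbing square, in the disc of $C$.

We check the hypotheses of Theorem \ref{surfacetheorem}. The surface $F_+$ is a Murasugi sum of discs and of the surfaces $F_\rho$ with $\rho$ positive. It is quasipositive by the claim, (Q2) and (Q3).

For $F_-$, consider a Seifert circle $C'$ which bounds a core region, with $C'\neq C$ in type (A). Its disc misses the co-cores. The part of $F_-$ on and inside $C'$ lies in a ball above this disc. It is a Murasugi sum of discs and of surfaces $S_\rho$ with $\rho$ negative, so it is quasinegative. These parts are the surfaces $N_i$, and they contain all of $\cB_-$. In $F_-$, the only bands through $u_e$ are $e$ and possibly some branches of $T$. Retracting these branches, together with the balls they carry, leaves $u_e$ surrounding $e$ alone. We then slide $u_e$ along its band, past any of the balls, to the co-core.

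Theorem \ref{surfacetheorem} now applies with $(q,m)=(3,6)$, and $\partial F^U=L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{parallel}]
After mirroring, the given crossings are positive. By ignoring some of them we may assume that $q\in\{3,4,6\}$. Let $\Theta$ consist of the two circles and these $q$ edges, and place the point at infinity in their region. Take $F=S$ and $U=\emptyset$, and define $F_0$ and $\cB_\pm$ as in the last proof. Then $F_0$ is the fiber of $T(2,q)$, and its co-cores miss all Seifert discs. The hypotheses of Theorem \ref{surfacetheorem} hold for the same reasons as before. The final statement follows because $2\in\Lbr(L)$ for a non-split alternating link \cite{OS05}.
\end{proof}

\subsection{Flat diagrams}

\begin{lemma}\label{flat}
If $L$ has a flat homogeneous diagram, then every non-zero root of $\Delta_L(t)$ is real and positive.
\end{lemma}

\begin{proof}
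Write the Seifert matrix $V$ in blocks according to $H_1(S)=\bigoplus_\rho H_1(S_\rho)$, and let $J=V-V^T$. By flatness each diagonal block is symmetric. On a cycle $\sum x_e e$ of $G_\rho$ the Seifert form takes the value $\mp\frac12\sum x_e^2$, where $\pm$ is the sign of $\rho$. So the diagonal blocks are definite. The blocks between non-adjacent regions vanish. For adjacent regions $\rho$ and $\rho'$, one of $V_{\rho\rho'}$ and $V_{\rho'\rho}$ vanishes, as in any Murasugi sum.

Put $z=t^{1/2}-t^{-1/2}$. The matrix $t^{1/2}V-t^{-1/2}V^T$ has diagonal blocks $zV_{\rho\rho}$. Its other non-zero blocks come in pairs $t^{\pm1/2}J_{\rho\rho'}$ and $t^{\mp1/2}J_{\rho'\rho}$. The regions form a tree, so conjugation by a diagonal matrix removes these powers of $t$. By flatness, $J_{\rho\rho'}=0$ when the two regions have the same sign. After grouping the regions by sign we obtain
\[\begin{bmatrix}-zP&R\\-R^T&zP'\end{bmatrix},\]
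where $R$ is real, and $P$ and $P'$ are real, symmetric and positive definite.

Let $(x,y)\neq0$ be a complex vector in the kernel of this matrix. Then $z\,x^*Px=x^*Ry$ and $z\,y^*P'y=\overline{x^*Ry}$, so
\[z\,y^*P'y=\bar z\,x^*Px.\]
If $z\neq0$, taking absolute values gives $y^*P'y=x^*Px>0$, and hence $z=\bar z$. So $z$ is real at every root. Then $t+t^{-1}=2+z^2\geq2$, which means that $t$ is real and positive.
\end{proof}

\begin{proof}[Proof of Corollary \ref{roots}]
By Theorem \ref{main} the diagram is flat, so Lemma \ref{flat} applies. Since $\Delta_K(1)\neq0$, there is no root on the unit circle, and the signature function vanishes. This also gives (1) and (2). The canonical surface of a non-trivial knot has non-zero intersection form. So a positive diagram of such a knot is never flat, which gives (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{braids}]
Every cyclic branched cover of $E_g$ is an L-space \cite{Te14}; see also \cite{IT20}. Connected sums of L-spaces are L-spaces. So (3) implies (2), which implies (1).

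Assume (1). By Theorem \ref{main} the closed braid diagram is flat. If $\sigma_i$ occurs $q_i$ times, then the corresponding summand of $S$ is the fiber of $T(2,\pm q_i)$. It must have genus zero, so $q_i\leq2$. Thus the summands are discs and Hopf bands, arranged in a line. Two consecutive Hopf bands are plumbed if their crossings alternate around the common Seifert circle, and flatness then forces their signs to be opposite. In all other cases the sum along that circle is a boundary connected sum. Hence $S$ is a boundary connected sum of linear plumbings of Hopf bands with alternating signs. Each plumbing has connected boundary because $K$ is a knot, so each is bounded by some $E_g$.
\end{proof}

\end{document}
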